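# VECTOR BUNDLES OF SMALL RANK ON GRASSMANNIANS WITHOUT INTERMEDIATE COHOMOLOGY

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

On a projective space, a vector bundle without intermediate cohomology is a sum of line bundles (Horrocks, [H]). On a quadric one only has to add the spinor bundles (Knörrer, [K]). Arrondo and Graña [AG] described these bundles on $G(1,4)$ and found that they move in families. We now know that every Grassmannian other than the projective spaces and $G(1,3)$ carries such families of arbitrarily large dimension ([CM2], [FP]; see the survey [O]). A list like Horrocks' can therefore be expected only when the rank is small.

On hypersurfaces, Bruns [B] showed that such bundles split when the dimension exceeds twice the rank, and a sharp bound is conjectured in [BGS]. On Grassmannians, the known classifications cover ranks two and three on $G(1,4)$ [M], irreducible homogeneous bundles [CM2], and bundles with additional vanishings (for instance [AM]).

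Here we give the list on all Grassmannians, up to a rank that grows like a power of the dimension. Let $G$ be the Grassmannian of $k$-dimensional quotients of $\mathbb C^{k+l}$, with $k\le l$. Let $m=kl$ be its dimension and $\mathcal Q$ the universal quotient bundle. Our main result (Theorem 3.2) is that, if
$$8000\,r^8\log m\le l^{1/4},$$
then **the bundles of rank $r$ on $G$ without intermediate cohomology are exactly the direct sums of Schur functors of $\mathcal Q$.** No stability is assumed. In particular, for each $r$ only finitely many Grassmannians carry a non-homogeneous bundle of rank $r$ without intermediate cohomology. The conclusion extends to other polarizations and to all irreducible compact Hermitian symmetric spaces.

We deduce this from a theorem of Hartshorne type on nef bundles (Theorem 2.5). On $\mathbb P^n$ it says that a nef bundle of fixed rank splits if its first Chern class is at most a constant times $n^{5/4}/\log n$. The Babylonian tower theorems ([BV], [CT], and [Sa] for Grassmannians) concern a fixed bundle that extends to larger spaces. In our situation the Chern classes grow with the dimension, and the main work is to control them.

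Holme and Schneider [HS] used positivity of Segre classes to constrain the Chern roots in rank two. We use all Schur classes, through a theorem of Schoenberg, to show that the Chern roots are nearly real. We then show that they are close to the Harder–Narasimhan slopes. This bounds the cohomology on a plane well enough to apply the criterion of Coandă and Trautmann [CT].

We have not optimized the exponents, and the results say nothing about small Grassmannians. The classification fails in rank $l$, so the largest range in which it holds is indeed polynomial in $l$.

The first section collects known results and some splitting criteria. The second treats nef bundles. The third contains the classification.

## §1. Preliminaries

We work over $\mathbb C$. Let $G$ be the Grassmannian of $k$-dimensional quotients of a vector space $V$ of dimension $k+l$, where $1\le k\le l$ and $m=kl\ge2$. Thus $G(1,4)$ is the case $k=2$, $l=3$. The quotients dominating a fixed $(k-1)$-dimensional quotient form a linear space $\mathbb P^l\subset G$, and every line of $G$ lies in such a space.

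**Definition.** A bundle on $G$ is *tautological* if it is a direct sum of Schur functors $S_\lambda\mathcal Q$, with $\lambda_1\ge\dots\ge\lambda_k$ arbitrary integers. A bundle *splits* if it is a direct sum of line bundles $\mathcal O(a)$.

By Bott's theorem, $S_\lambda\mathcal Q$ has cohomology only in degrees divisible by $l$. It has no intermediate cohomology in any twist if and only if $\lambda_i-\lambda_{i+1}<l$ for all $i$. Its rank is larger than each $\lambda_i-\lambda_{i+1}$.

We write $X$ for a rational homogeneous variety of Picard number one and dimension $m$, and $h$ for the ample generator. For $\gamma\in H^{2j}(X,\mathbb Q)$ put $\deg\gamma=\gamma\cdot h^{m-j}/h^m$. We identify $c_1$ with its degree, and slopes are $\mu=c_1/\operatorname{rk}$. We use the following facts.

**a)** The Schur polynomials in the Chern classes of a nef bundle have non-negative integral over every subvariety of the corresponding dimension ([DPS], Theorem 2.5). Hence so do the skew Schur polynomials and the classes $c_1^j-c_j$.

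**b)** (Schoenberg, [Sc]) Let $\sum\gamma_jz^j$ be a real polynomial of degree $N\geq1$ with $\gamma_0=1$. If all minors of order at most $q$ of the matrix $(\gamma_{j-i})$ are non-negative, then the polynomial has no zero with $|\arg z|<\pi q/(N+q-1)$.

**c)** A stable or semistable torsion-free sheaf remains so on general complete intersections of large degree. A semistable sheaf satisfies Bogomolov's inequality $2\deg ch_2\le \operatorname{rk}\cdot\mu^2$ ([HL], Chapters 3 and 7). On a surface, a stable sheaf with vanishing discriminant is locally free and projectively flat [D].

**d)** (Grauert–Mülich) Consecutive terms of the splitting type of a semistable torsion-free sheaf on a general line of $G$ differ by at most one. The standard proof ([HL], §3.1) applies: the universal line has fibers $\mathbb P^{k-1}\times\mathbb P^{l-1}$ over $G$, and its relative tangent bundle restricts to each line as a sum of copies of $\mathcal O(-1)$.

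The first lemma is Horrocks' argument; compare [AY].

**Lemma 1.1.** *Let $Y$ be a smooth polarized variety of dimension at least three. Let $Y'\in|\mathcal O_Y(e)|$ be smooth, with $H^1(\mathcal O_{Y'}(j))=0$ for all $j$. A reflexive sheaf $N$ on $Y$ splits if $N|_{Y'}$ does.*

*Proof.* Let $N_0$ be a split bundle with the same restriction. We have $H^1(N_0^\vee\otimes N(j))=0$ for $j\ll0$, because $N$ has depth at least two. By restriction to $Y'$ and induction, this holds for all $j$. So the isomorphism on $Y'$ lifts to a map $N_0\to N$. This map is an isomorphism off a finite set, hence everywhere by reflexivity. ∎

**Lemma 1.2.** *Let $W$ be a bundle on $\mathbb P^2$ with splitting type $a_1\ge\dots\ge a_r$ on some line $L$. Put $d(W)=\frac12\sum a_i^2-ch_2(W)$. Then $d(W)\ge0$ and*
$$\sum_{j\in\mathbb Z}h^1(W(j))\le d(W)\,\bigl(a_1-a_r+2d(W)\bigr).$$

*Proof.* Write $d=d(W)$ and $W_0=\bigoplus\mathcal O(a_i)$. Restriction to $L$ gives $h^0(W(j))\le h^0(W_0(j))$, and duality gives the same inequality for $h^2$. Since $\chi(W(j))=\chi(W_0(j))-d$, we get $h^1(W(j))\le d$.

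For $j\ge-a_r$ the map $H^1(W(j-1))\to H^1(W(j))$ is onto. If it is injective for one such $j$, then $H^0(W(j))\to H^0(W|_L(j))$ is onto, and this persists for all larger $j$. In that case $H^1(W(j-1))=0$. Hence $h^1(W(j))=0$ for $j\ge d-a_r-1$, and by duality also for $j\le-a_1-d-2$. ∎

The next result is due to Coandă and Trautmann [CT]. We recall the proof.

**Lemma 1.3.** *Let $E$ be a bundle on $\mathbb P^l$, and let $W$ be its restriction to a plane $\Pi$. If $\sum_{j>0}h^1(\mathcal End\,W(-j))<l-2$, then $E$ splits.*

*Proof.* Let $B$ be the polynomial ring in the $l-2$ equations of $\Pi$, and let $p$ be a linear projection onto $\Pi$. We build a homogeneous ideal $J\subset B$ degree by degree. Suppose that $E\cong p^*W$ on the scheme defined by $J+B_+^{\,j}$. The obstruction to extending this isomorphism to $J+B_+^{\,j+1}$ lies in $H^1(\mathcal End\,W(-j))\otimes(B/J)_j$. It vanishes once its coefficients are added to $J$.

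The resulting ideal has fewer than $l-2$ generators, so it has a non-trivial zero. This zero defines a $\mathbb P^3\supset\Pi$ in which $E\cong p^*W$ on every infinitesimal neighbourhood of $\Pi$.

Let $N$ be the reflexive extension of $p^*W$ to $\mathbb P^3$. Since $H^1(\mathcal Hom(N,E|_{\mathbb P^3})(-j))=0$ for $j\gg0$, we obtain $N\cong E|_{\mathbb P^3}$ as in Lemma 1.1. So $N$ is free at the center of the projection, which means that $\bigoplus_jH^0(W(j))$ is a free module. Hence $W$ splits, and Lemma 1.1 applies. ∎

**Lemma 1.4.** *Let $E$ be a bundle of rank $r$ on $X$, with $m\ge3$. Let $f:\mathbb P^1\to X$ have degree $e>0$. Suppose that the pull-back of $E$ by a general translate of $f$ is $\bigoplus\mathcal O(e\lambda_i)$, with $\lambda_i\in\mathbb Q$, and that $2\deg ch_2(E)=\sum\lambda_i^2$. Then $E$ splits.*

*Proof.* Refine the Harder–Narasimhan filtration of $E$ to one with stable torsion-free factors $F_\nu$. Let $\mu_1\ge\dots\ge\mu_r$ be the slopes, each repeated according to the rank. A general translate of $f$ avoids the singular loci of the $F_\nu$, so $(\mu_i)$ is majorized by $(\lambda_i)$. Hence
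$$\sum\lambda_i^2=2\deg ch_2(E)\le\sum\mu_i^2\le\sum\lambda_i^2,$$
and every $F_\nu$ attains equality in Bogomolov's inequality.

Let $S$ be a general complete intersection surface of large degree. It is simply connected, so by c) each $F_\nu|_S$ is a line bundle, necessarily of the form $\mathcal O_S(a)$. Since $H^1(\mathcal O_S(j))=0$ for all $j$, the bundle $E|_S$ splits. Now apply Lemma 1.1 repeatedly. ∎

## §2. Characterization of nef bundles with small first Chern class

We write $s_j$ for the $j$-th complete symmetric function of the Chern roots. The first lemma bounds these classes by slopes. It uses the count of sections familiar from the Le Potier–Simpson estimate ([HL], §3.3).

**Lemma 2.1.** *Let $E$ be a nef bundle on $X$, let $F$ be a torsion-free quotient of rank $p\ge1$, and let $\rho\ge\mu_{\max}(F)$. Let $\pi:\widetilde X\to X$ be birational, with $\widetilde X$ smooth and projective, and suppose that $F$ induces a locally free quotient $\widetilde F$ of $\pi^*E$. Then*
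$$0\le\deg\pi_*s_j(\widetilde F)\le\binom{j+p-1}{j}\rho^j\qquad(0\le j\le m).$$

*Proof.* Cut $\widetilde X$ by general members of $\pi^*|\mathcal O(e)|$, with $e$ large. This gives a flag $\widetilde X=Y_m\supset\dots\supset Y_1\supset Y_0$. By c), and because tensor products of semistable bundles on a curve are semistable, $H^0(Y_1,S^n\widetilde F(-i))=0$ for $i>n\rho$.

Let $j\ge1$. Filtering sections by their successive orders of vanishing along the flag gives
$$h^0(Y_j,S^n\widetilde F)\le\binom{n+p-1}{p-1}\binom{\lfloor n\rho/e\rfloor+j}{j}\,e^mh^m .$$
Since $\widetilde F$ is nef, the left side equals
$$\deg\pi_*s_j(\widetilde F)\cdot e^{m-j}h^m\,\frac{n^{j+p-1}}{(j+p-1)!}+o(n^{j+p-1}).$$
Compare the leading terms. ∎

In the next three statements we fix integers $r\ge2$ and $T\ge m$ such that
$$2000\,r^4\,T\log m\le m\,l^{1/4},\tag{2.1}$$
and we put
$$\delta=\frac{72\,r\,T\log m}{m}.$$
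Then $m\ge l>10^{12}$, $\ r\le l^{1/16}$, $\ T\le m^2$ and $r\le\delta\le T$.

**Lemma 2.2.** *Let $P(z)=\prod_{i=1}^r(1-\lambda_iz)$ with $|\lambda_i|\le3T$, and let $N(z)=\prod_{i=1}^q(1-\nu_iz)$ with $0\le q<r$. Let $\rho\in[T,2T]$. Suppose that the Taylor coefficients $v_j$ of $N/P$ satisfy $|v_j|\le(m+1)^r\rho^j$ for $j\le m$. Then there is $R\in[\rho+\delta,\rho+2\delta]$ such that at most $q$ of the $\lambda_i$ have modulus larger than $R$. If exactly $q$ do, then*
$$\Bigl|\sum_i\nu_i^j-\sum_{|\lambda_i|>R}\lambda_i^j\Bigr|\le m^{-11}\qquad(j=1,2).$$

*Proof.* Choose $R$ in the interval at distance at least $\delta/2r$ from every $|\nu_i|$. Since $R\le4T$, on the circle $|z|=1/R$ we have
$$|N|\ge(\delta/8rT)^q\ge m^{-r}.$$
Put $v=\sum_{j\le m}v_jz^j$. Then $Pv-N$ is the part of $Pv$ of degree larger than $m$, and it involves only the $v_j$ with $j>m-r$. Also $\rho/R\le e^{-\delta/3T}$. So on the same circle
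$$|Pv-N|\le4^r\,r\,(m+1)^r(\rho/R)^{m/2}\le m^{3r}\,m^{-12r}.$$
Thus $g=Pv/N$ satisfies $|g-1|\le m^{-16}$ on the circle. By Rouché's theorem, $Pv$ and $N$ have the same number of zeros inside it. This gives the first claim.

If $P$ has $q$ zeros inside, then so does $N$, and $v$ has none. Since $g=1+O(z^{m+1})$, the difference to be estimated is, up to sign,
$$\frac1{2\pi i}\oint z^{-j}\,\frac{g'}g\,dz=\frac j{2\pi i}\oint z^{-j-1}\log g\,dz .$$
Its modulus is at most $4R^2m^{-16}\le m^{-11}$. ∎

**Proposition 2.3.** *Let $E$ be a nef bundle of rank $r$ on $G$ with $c_1(E)\le T$. If every $c_j(E)$ is a multiple of $h^j$, then $E$ splits.*

*Proof.* Write $c_j(E)=\gamma_jh^j$ and $\sum\gamma_jz^j=\prod(1+\lambda_iz)$, with $\operatorname{Re}\lambda_1\ge\dots\ge\operatorname{Re}\lambda_r$. Let $\mu_1\ge\dots\ge\mu_r$ be the Harder–Narasimhan slopes of $E$, repeated according to the ranks.

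*Step 1: the roots are nearly real.* A minor of $(\gamma_{j-i})$ of order at most $\lfloor m/r\rfloor$ is zero, or is the degree of a skew Schur polynomial of weight at most $m$. By a) it is non-negative. By b), every non-zero $\lambda_i$ satisfies $|\arg\lambda_i|\le\pi r^2/m$. Since $\sum\lambda_i\le T$, we get
$$0\le\operatorname{Re}\lambda_i\le T,\qquad|\operatorname{Im}\lambda_i|\le4r^2T/m\le r\delta .$$
Also $0\le\mu_i\le T$, and $E^\vee(c_1)=\bigwedge^{r-1}E$ is nef.

We now replace $E$ by $E(T)$. Then $E$ and $E^\vee(3T)$ are both nef. For both, the slopes and the real parts of the roots lie in $[T,2T]$, and the roots have modulus at most $3T$.

*Step 2: the roots are close to the slopes.* Let $E'\subset E$ be a term of the Harder–Narasimhan filtration, of rank $q$ with $0\le q<r$, and let $F=E/E'$. Let $\mathfrak a$ be the ideal of zeros of $\det E'\to\bigwedge^qE$. It defines the locus where $E'$ is not a subbundle, which has codimension at least two.

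Choose a smooth birational model $\pi:\widetilde G\to G$ on which $\mathfrak a$ becomes $\mathcal O(-D)$. There we have an exact sequence of bundles
$$0\to\widetilde E'\to\pi^*E\to\widetilde F\to0,\qquad c_1(\widetilde E')=\pi^*c_1(E')+D .$$
Put
$$P(z)=\prod(1-\lambda_iz),\qquad N(z)=\sum(-1)^j\deg\pi_*c_j(\widetilde E')\,z^j .$$
The Chern classes of $E$ are multiples of powers of $h$. So the Whitney and projection formulas show that the $j$-th coefficient of $N/P$ is $\deg\pi_*s_j(\widetilde F)$ for $j\le m$. By Lemma 2.1, we may apply Lemma 2.2 with $\rho=\mu_{q+1}$. It gives $\operatorname{Re}\lambda_{q+1}\le\mu_{q+1}+2\delta$.

As this holds for every term of the filtration, $\operatorname{Re}\lambda_i\le\mu_i+2\delta$ for all $i$. The $\lambda_i$ and the $\mu_i$ have the same sum, so Step 1 yields
$$|\lambda_i-\mu_i|\le3r\delta\qquad(1\le i\le r).\tag{2.2}$$

*Step 3: large gaps.* Say that there is a *large gap* at $q$ if $\mu_q-\mu_{q+1}>6r\delta$. In this case (2.2) shows that $\lambda_1,\dots,\lambda_q$ have modulus larger than $R$. So the second part of Lemma 2.2 applies, and in particular
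$$\Bigl|\sum_{i\le q}(\lambda_i-\mu_i)\Bigr|\le m^{-11}.\tag{2.3}$$
We claim that $E'$ is then a subbundle off a set of codimension at least three.

Let $\sigma',e'$ be the first two elementary symmetric functions of $\lambda_1,\dots,\lambda_q$, and let $\sigma'',e''$ be those of the remaining roots. Below, implied constants are absolute. Since $3rT\le m^3$, Lemma 2.2 gives
$$\deg\pi_*c_2(\widetilde E')=e'+O(m^{-8}).$$
Apply the same argument to $E^\vee(3T)$, whose corresponding subbundle on $\widetilde G$ is $\widetilde F^\vee(3T)$. After untwisting, it gives
$$\deg\pi_*c_2(\widetilde F)=e''+O(m^{-8}).$$
Since $\deg c_2(E)=e'+e''+\sigma'\sigma''$, we obtain
$$\deg\pi_*\bigl(c_1(\widetilde E')\,c_1(\widetilde F)\bigr)=\sigma'\sigma''+O(m^{-8}).$$
The left side equals $c_1(E')\,c_1(F)+\deg(-\pi_*D^2)$. By (2.3), $c_1(E')\,c_1(F)=\sigma'\sigma''+O(m^{-8})$. Therefore $\deg(-\pi_*D^2)=O(m^{-8})$, and this is less than $1/4$.

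Now $-\pi_*D^2$ is the sum of the codimension two components of the zero locus of $\mathfrak a$, each taken with its Samuel multiplicity ([F], §4.3). A non-zero effective cycle of codimension two has degree at least $1/4$. This is clear for $k=1$. For $k\ge2$, the hook length formula gives the degrees
$$\frac{(k+1)(l-1)}{2(m-1)}\qquad\text{and}\qquad\frac{(k-1)(l+1)}{2(m-1)}$$
for the two Schubert classes. So there are no components of codimension two, as claimed.

*Step 4: restriction to a plane.* Keep only the terms of the filtration at large gaps, and call the successive quotients $E_\nu$. Take a general translate of a flag $L\subset\Pi\subset\mathbb P^l\subset G$, where $L$ is a line and $\Pi$ a plane. By Step 3, the $W_\nu=E_\nu|_\Pi$ are vector bundles, and they are the quotients of a filtration of $E|_\Pi$.

List the splitting types of the $W_\nu$ on $L$ consecutively as $a_1,\dots,a_r$. Let $b_i$ be the slope of the $E_\nu$ to which the index $i$ belongs, and put $w=7r^2\delta$. The slopes $\mu_i$ within one $E_\nu$ differ by at most $6r(r-1)\delta$. So (2.2) and d) give
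$$|\lambda_i-b_i|\le w,\qquad|a_i-b_i|\le w .$$
Using (2.3) to bound the last sum below,
$$\sum_\nu d(W_\nu)=\tfrac12\sum(a_i-b_i)^2-\tfrac12\sum(\lambda_i-b_i)^2+\sum b_i(a_i-\lambda_i)\le rw^2+1\le2rw^2 .$$

The bundle $\mathcal End\,E|_\Pi$ is filtered by the $W_\kappa^\vee\otimes W_\nu$. The splitting type of each of these lies in an interval of length $4w$. Moreover
$$d(W_\kappa^\vee\otimes W_\nu)=\operatorname{rk}W_\nu\cdot d(W_\kappa)+\operatorname{rk}W_\kappa\cdot d(W_\nu),$$
so these numbers add up to at most $4r^2w^2$. By Lemma 1.2,
$$\sum_jh^1(\mathcal End\,E|_\Pi(j))\le4r^2w^2(4w+8r^2w^2)\le48\,(rw)^4 .$$
By (2.1), $rw=504\,r^4T\log m/m\le l^{1/4}/3$. The last sum is therefore less than $l-2$, and Lemma 1.3 shows that $E|_{\mathbb P^l}$ splits.

Comparing Chern classes, $E|_{\mathbb P^l}=\bigoplus\mathcal O(\lambda_i)$. Since $2\deg ch_2(E)=\sum\lambda_i^2$, Lemma 1.4 shows that $E$ splits. ∎

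When $k>r$, the hypothesis on the Chern classes is automatic. We prove this with Steenrod operations, in the spirit of Adams and Mahmud [AdM].

**Lemma 2.4.** *Let $E$ be a nef bundle of rank $r<k$ on $G$ with $c_1(E)\le T$. Then every $c_j(E)$ is a multiple of $h^j$.*

*Proof.* In degree $j\le l$, the group $H^{2j}(G,\mathbb Z)$ consists of the symmetric polynomials of degree $j$ in the Chern roots $x_1,\dots,x_k$ of $\mathcal Q$. Let $p$ be a prime with $r^2<p\le l-r+1$. Consider
$$f=\sum_j(-1)^jc_j(E)\,z^{r-j}\in\mathbb F_p[z,x_1,\dots,x_k].$$
Write $y=(z,x_1,\dots,x_k)$ and $\theta=\sum y_i^p\,\partial/\partial y_i$.

The first Steenrod power is a derivation that sends each Chern root to its $p$-th power. If $\alpha_i$ are the Chern roots of $E$, this gives
$$\theta f=f\cdot\sum_i(z-\alpha_i)^{p-1}.$$
The cohomology classes involved have degree at most $r+p-1\le l$, so this is an identity of polynomials. As $r<p$, each irreducible factor $g$ of $f$ over $\overline{\mathbb F}_p$ divides $\theta g$.

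We claim that $g$ is linear. Let $u$ be a smooth point of the hypersurface $Z=\{g=0\}$. The directional derivative
$$g_u=\sum u_i^p\,\frac{\partial g}{\partial y_i}=\theta g-\sum(y_i-u_i)^p\,\frac{\partial g}{\partial y_i}$$
vanishes on $Z$ to order at least $p$ at $u$. If $g_u\ne0$, then it is prime to $g$, and Bézout's theorem bounds this order by $r^2<p$. Hence $g_u=0$. The directions in which the derivative of $g$ vanishes identically form a proper linear subspace. It contains $(u_i^p)_i$ for every smooth point $u$. So $Z$ lies in a hyperplane, as claimed.

Thus $f=\prod_{i=1}^r(z-\ell_i(x))$ with the $\ell_i$ linear. The symmetric group permutes the $\ell_i$, and a linear form that is not symmetric has at least $k>r$ conjugates. So every $\ell_i$ is a multiple of $h=\sum x_i$, and $c_j(E)$ is a multiple of $h^j$ modulo $p$.

Now expand $c_j(E)=\sum a_\tau\sigma_\tau$ and $h^j=\sum f_\tau\sigma_\tau$ in Schubert classes. We have $f_{(j)}=1$ and $f_\tau\le j!$. By a), $0\le a_\tau\le T^jf_\tau$. The integer $a_\tau-f_\tau a_{(j)}$ therefore has absolute value at most $(rT)^r\le l^{4r}<e^{l/4}$. It is divisible by all primes in $(r^2,l-r+1]$, and their product exceeds $e^{l/4}$ by Chebyshev's estimates. Hence it is zero. ∎

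**Theorem 2.5.** *Let $E$ be a nef bundle of rank $r$ on $G$ such that*
$$2000\,r^6\,(c_1(E)+m)\log m\le m\,l^{1/4}.$$
*Then $E$ is tautological. If $k=1$ or $k>r$, then $E$ splits.*

*Proof.* We may assume $r\ge2$. If $k>r$, apply Lemma 2.4 and Proposition 2.3 with $T=c_1(E)+m$.

Suppose that $k\le r$. Let $U\subset\operatorname{Hom}(V,\mathbb C^k)$ be the open set of surjective maps. It is a principal $GL_k$-bundle over $G$, and its complement has codimension $l+1$. Pull $E$ back to $U/\mathbb C^*$, and let $N$ be the reflexive extension to $\mathbb P^{k(k+l)-1}$.

A general linear space $\mathbb P^l$ is contained in $U/\mathbb C^*$. On it, $N$ is a nef bundle with first Chern class $k\,c_1(E)$. Since $k\le r$, condition (2.1) holds for $\mathbb P^l$ with $T=k(c_1(E)+m)$. So $N|_{\mathbb P^l}$ splits by Proposition 2.3. A reflexive sheaf stays reflexive on general linear sections, so $N$ splits by Lemma 1.1.

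The sections of the pull-back of $E$ to $U$ therefore form a free graded module over the coordinate ring of $\operatorname{Hom}(V,\mathbb C^k)$. The group $GL_k$ acts compatibly on this module. By reductivity, the module has a $GL_k$-stable space of free generators. Hence $E$ is the bundle associated with that representation of $GL_k$, and so it is tautological. ∎

## §3. Vector bundles without intermediate cohomology

**Definition.** Let $d\ge1$. A bundle $E$ on $X$ has *no intermediate cohomology with respect to $\mathcal O(d)$* if $H^i(E(dj))=0$ for $0<i<m$ and all $j\in\mathbb Z$. When $d=1$ we omit the reference to $\mathcal O(d)$.

The next lemma reduces the classification to nef bundles whose first Chern class is linear in $m$.

**Lemma 3.1.** *Let $m\ge2$, and let $E$ be a bundle of rank $r$ on $X$ without intermediate cohomology with respect to $\mathcal O(d)$. Then at least one of the following holds:*

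*a) $E$ is an extension of two non-zero bundles with the same property.*

*b) Some twist of $E$ is globally generated and has $c_1\le3r^2dm$.*

*Proof.* Put $A=\mathcal O(d)$. The ring $R=\bigoplus H^0(A^j)$ is generated in degree one, and $M=\bigoplus H^0(E\otimes A^j)$ is a maximal Cohen–Macaulay $R$-module. Choose general $x_0,\dots,x_m\in R_1$ and let $B=\mathbb C[x_0,\dots,x_m]$. As a $B$-module,
$$M=\bigoplus_jB(-j)^{n_j}.$$

Let $C$ be the curve $x_2=\dots=x_m=0$. Then $n_j$ is the second difference of the function $j\mapsto h^0(E|_C\otimes A^j)$. Let $\eta_1\ge\dots\ge\eta_r$ be the Harder–Narasimhan slopes of $E|_C$, divided by $\deg A|_C$. Since $X$ is Fano, $\deg\omega_C<(m-1)\deg A|_C$. By Riemann–Roch, the function above is linear on every interval that avoids all the intervals $[-\eta_i,\,m-1-\eta_i]$. So $n_j=0$ unless $j\in[-\eta_i,\,m+1-\eta_i]$ for some $i$. In particular, at most $r(m+2)$ of the $n_j$ are non-zero.

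Suppose that $n_{j_0}=0$ for some $j_0$ lying between two non-zero terms. The submodule $M'=\bigoplus_{j<j_0}B(-j)^{n_j}$ contains $M_{\le j_0}$, so it is stable under $R_1$. Thus $M'$ and $M/M'$ are non-zero maximal Cohen–Macaulay $R$-modules, and a) holds.

Otherwise, after a twist, $n_j=0$ unless $-r(m+2)<j\le0$. Then $E$ is globally generated. Since $E|_C\otimes A^{-r(m+2)}$ has no sections, we have $\eta_1\le r(m+2)+m-1\le3rm$. This gives b). ∎

We can now prove the main result.

**Theorem 3.2.** *Let $r$ and $d$ be positive integers with*
$$8000\,d\,r^8\log m\le l^{1/4}.\tag{3.1}$$
*A vector bundle of rank $r$ on $G$ has no intermediate cohomology with respect to $\mathcal O(d)$ if and only if it is tautological.*

*Proof.* Since $r<l$, a tautological bundle of rank $r$ has no intermediate cohomology by Bott's theorem.

For the converse we use induction on $r$ and Lemma 3.1. In case a), the bundle is an extension of two tautological bundles. The extension is trivial, because $H^1(S_\lambda\mathcal Q)=0$ for all $\lambda$ when $l\ge2$. In case b), a twist of the bundle is nef and satisfies $c_1+m\le4r^2dm$. It is then tautological by Theorem 2.5. ∎

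**Remark.** For $l$ large and $d=1$, condition (3.1) holds for all $r\le l^{1/33}$. When $k\ge2$, the theorem cannot be extended to rank $l$. Indeed, the universal subbundle has rank $l$ and no intermediate cohomology. It is not tautological, since it does not split on $\mathbb P^l$.

Recall that $E$ is an *Ulrich bundle* if $E(-1),\dots,E(-m)$ have no cohomology at all. Such a bundle has no intermediate cohomology. The irreducible homogeneous ones on $G$ were determined in [CM1].

**Corollary 3.3.** *Assume (3.1) with $d=1$, and let $E$ be a bundle of rank $r$ on $G$ without intermediate cohomology.*

*a) If $r<k$, then $E$ splits.*

*b) If $r=k$, then $E$ splits or is a twist of $\mathcal Q$ or of $\mathcal Q^\vee$.*

*c) If $k\ge2$, then $E$ is not Ulrich. Hence, for $k\geq 2$ and $l$ large, every Ulrich bundle on $G$ has rank larger than $l^{1/33}$.*

*Proof.* The only non-trivial representations of $SL_k$ of dimension at most $k$ are the standard one and its dual. This gives a) and b).

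By Bott's theorem, the twists in which $S_\lambda\mathcal Q$ has no cohomology form a union of $k$ intervals of $l$ integers. The first two intervals are shifted by $\lambda_1-\lambda_2+1$ from each other. For an Ulrich summand the intervals must be disjoint. So $\lambda_1-\lambda_2\ge l-1$, and the rank is at least $l>r$. This gives c). ∎

Finally, we extend the classification to the remaining Hermitian symmetric spaces.

**Theorem 3.4.** *There is an absolute constant $C$ with the following property. Let $X$ be an irreducible compact Hermitian symmetric space of dimension $m\ge C\,d^9r^{72}$. Then every bundle of rank $r$ on $X$ without intermediate cohomology with respect to $\mathcal O(d)$ is homogeneous. It splits unless $X$ is a Grassmannian with $2\le k\le r$.*

*Proof.* For a Grassmannian we have $l\ge\sqrt m$, so (3.1) holds when $C$ is large, and Theorem 3.2 applies. We may therefore assume that $X$ is a quadric, a Lagrangian Grassmannian or a spinor variety. In each case $H^4(X,\mathbb Q)=\mathbb Qh^2$.

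We choose a Grassmannian $Y\subset X$. On a quadric, take a maximal linear space. Otherwise $X$ parametrizes maximal isotropic subspaces of $W\oplus W^*$. We then take for $Y$ the subspaces $K\oplus K^\perp$, with $K\subset W$ of dimension $\lfloor\frac12\dim W\rfloor$. In all cases $\dim Y\ge m/3$, and $h|_Y$ is at most twice the Plücker class. Moreover $Y$ has $k=1$ or $k>r$.

By Lemma 3.1 and induction on $r$, we may assume that the bundle $E$ is nef with $c_1(E)\le3r^2dm$. For $C$ large, Theorem 2.5 shows that $E$ splits on every translate of $Y$. The Chern classes determine the splitting, so we can write it as $\bigoplus\mathcal O(\lambda_ih)$, with $\lambda_i\in\frac12\mathbb Z$ independent of the translate. Then $2\,ch_2(E)=\bigl(\sum\lambda_i^2\bigr)h^2$ on $Y$, and hence on $X$. Lemma 1.4, applied to a line of $Y$, shows that $E$ splits. ∎
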